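\documentclass{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}
\usepackage[a4paper,total={6in,9in}]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\HG}{\textup{(HG)}}
\newcommand{\Hb}{\textup{(H$\beta$)}}

\title{\sc Analyticity across the coexistence line for the Ising model on nonamenable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
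We investigate the regularity of the ordered phase of the Ising model on nonamenable quasi-transitive graphs. At every temperature below the critical one, we show that the partition functions with plus boundary condition have no zeros in a complex neighbourhood of zero field that does not depend on the volume. It follows that the plus state is jointly analytic in the temperature and the field across the whole coexistence line, and that it responds analytically to arbitrary finite-range perturbations. In particular, the spontaneous magnetization is analytic, and the essential singularity that Isakov found on $\Z^d$ is absent. The proof combines the expansion of the graph with a comparison principle for ratios of complex partition functions.
\end{abstract}

\section{Introduction}
This paper concerns the Ising partition functions
\begin{equation}\label{eq:Z}
Z_\Lambda(h)=2^{-|\Lambda|}\sum_{\sigma\in\{\pm1\}^\Lambda}\exp\Big(\beta\sum_{xy\in E_\Lambda}\sigma_x\sigma_y+\sum_{x\in\Lambda}h_x\sigma_x\Big)
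\end{equation}
on an infinite graph $G=(V,E)$. Here $\Lambda\subset V$ is finite, $E_\Lambda$ consists of the edges that meet $\Lambda$, and all spins outside $\Lambda$ equal $+1$. For a constant real field $h$, the associated measures converge to the plus state $\mu^+_{\beta,h}$ as $\Lambda\uparrow V$. At $h=0$ this state is magnetized once $\beta$ exceeds a critical value $\beta_c$. The set $(\beta_c,\infty)\times\{0\}$ is called the coexistence line.

We address two classical questions. Is the plus state analytic along this line, and can it be continued analytically through it? For nonamenable quasi-transitive graphs we answer both in the affirmative. More precisely, for every $\beta>\beta_c$ we obtain the following.
\begin{enumerate}[(i)]
\item The functions $Z_\Lambda$ have no zeros in a polydisc $|h_x|\le r$, where $r>0$ is independent of $\Lambda$ (Theorem~\ref{thm:zero}).
\item The plus state depends analytically on every small finite-range perturbation of the interaction, with no symmetry or sign condition (Theorem~\ref{thm:analytic}).
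\item All local observables are jointly analytic in the temperature and the field near $(\beta,0)$. Property (i) characterizes nonamenability (Corollary~\ref{cor:qt}).
\end{enumerate}

\paragraph{Analyticity on regular lattices}
The theorem of Lee and Yang \cite{LY} excludes zeros of \eqref{eq:Z} when all fields have positive real part, but it leaves no margin around $h=0$. Mean-field theory predicts that each phase continues through $h=0$ to a metastable branch. Isakov \cite{Isakov} disproved this on $\Z^d$, $d\ge2$, at low temperature, where the $n$-th derivative of the pressure grows like $(n!)^{d/(d-1)}$ up to exponential factors; see also \cite{FP}. Regularity along the line is also hard to obtain outside the perturbative regime. On $\Z^d$ it was established by Ott \cite{Ott} for the pressure, and only recently by D'Alimonte and Gassmann \cite{DG} for the spontaneous magnetization. The underlying mixing estimates \cite{DGR,GPPS} use Euclidean coarse graining.

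\paragraph{Phases on nonamenable graphs}
Jonasson and Steif \cite{JS} showed that on nonamenable graphs two phases coexist in a small field if the temperature is low enough. Ray and Spinka \cite{RS} obtained finer stability properties in the same regime. For the whole ordered phase, the closest result known to us is due to Hutchcroft \cite{Hut}. He proved that on unimodular transitive nonamenable graphs the plus state is locally H\"older continuous in $(\beta,h)\in[0,\infty)^2$. For Bernoulli percolation on transitive nonamenable graphs, Hermon and Hutchcroft \cite{HH} deduced supercritical analyticity from an exponential bound on finite clusters. That deduction uses the fact that the probability of a given cluster is a polynomial in the parameter. For the Ising model it involves a ratio of partition functions, and the denominator could vanish.

\paragraph{Drift on trees}
A related effect of expansion appears in the work of Hupkes, Juki\'c, Stehl\'{\i}k and \v{S}v\'{\i}gler \cite{HJSS} on bistable differential equations on $k$-ary trees. They observe that the coupling contains an advection term with coefficient $k-1$. Using profiles $1-l^{-\xi}$ with $1<l<k$ in a comparison principle, they show that this drift can overcome the bias of the nonlinearity.

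The number $k-1$ is the Cheeger constant of the tree, and the Cheeger constant also enters our estimates for spin systems. Lemma~\ref{lem:drift} shows that a loss of magnetization costs a proportional amount of coupling energy, also in the presence of weights $l^{\xi}$ modelled on these profiles. This suppresses the large, cheap droplets that cause the singularity on $\Z^d$.

\paragraph{Comparison principle}
We switch on a complex field along a ray and follow the ratios between partition functions with and without a deleted set $S$. These ratios solve a closed quadratic system of differential equations, which we compare with an explicit exponential supersolution. The main obstacle is that $S$ may shield a large region from the boundary. Quadratic terms could count such a region twice, which would double the exponent. We avoid this by enclosing $S$ in a hull and pinning the hull to $+1$ in one of the two factors.

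Several ingredients are borrowed. The integration over the temperature in \S\ref{sec:surface} follows Lebowitz and Pfister \cite{LP}, and the hull resembles the isolated cores of Vir\'ag \cite{Virag}. Bounding a finite cluster through its contacts with the infinite one is the strategy of \cite{HH,Hut2,DERST}, and the fluctuation argument we use for it goes back to \cite{AKN}. The passage from fields to general interactions is an Asano contraction \cite{Asano}.

\paragraph{Organization}
The main results are stated in \S\ref{sec:main}, and \S\ref{sec:tools} collects our comparison tools. Hulls are constructed in \S\ref{sec:surface}. In \S\ref{sec:real} we estimate random current clusters at zero field. We use this estimate in \S\ref{sec:complex} to exclude complex zeros. The analyticity statements follow in \S\ref{sec:general}, and \S\ref{sec:ex} contains two examples.

\section{Main results}\label{sec:main}
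For $K\subset V$, let $\partial K$ be the set of adjacent pairs $(x,z)$ with $x\in K$ and $z\notin K$. We write $\sigma_A=\prod_{x\in A}\sigma_x$ and impose the following conditions.
\begin{itemize}
\item[\HG] The graph $G$ is infinite, simple and connected, with degrees at most $\Delta$. There is $\iota>0$ such that $|\partial K|\ge\iota|K|$ for all finite $K\subset V$.
\item[\Hb] There is $0<\beta_0<\beta$ such that $m_0:=\inf_{x\in V}\mu^+_{\beta_0,0}(\sigma_x)>0$.
\end{itemize}
No symmetry of $G$ is required. If $G$ is quasi-transitive, then \Hb{} is equivalent to $\beta>\beta_c$. Unless stated otherwise, constants depend only on $(\Delta,\iota,m_0,\beta_0,\beta)$.

\subsection{Complex fields}
Our central result provides the margin that the Lee--Yang theorem lacks.

\begin{theorem}\label{thm:zero}
Assume that \HG{} and \Hb{} hold. Then there exists $r>0$ such that $Z_\Lambda(h)\ne0$ for every finite $\Lambda\subset V$ and every $h\in\C^\Lambda$ with $\max_x|h_x|\le r$.
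\end{theorem}

\subsection{General interactions}
Let $\mathcal X_R$ be the family of nonempty vertex sets of diameter at most $R$. For $\phi\in\ell^\infty(\mathcal X_R;\C)$ we put
\begin{equation}\label{eq:pert}
H_\phi=\sum_{X\in\mathcal X_R,\ X\cap\Lambda\neq\emptyset}\phi_X\sigma_X,\qquad
\mu_{\Lambda,\phi}(\sigma_A)=\frac{\av{\sigma_Ae^{H_\phi}}_\Lambda}{\av{e^{H_\phi}}_\Lambda},
\end{equation}
where $\av{\cdot}_\Lambda$ is the expectation associated with \eqref{eq:Z} at $h=0$. This covers changes of the field and the temperature, as well as inhomogeneous many-body terms.

\begin{theorem}\label{thm:analytic}
Assume that \HG{} and \Hb{} hold and pick $R\ge1$. Then there exist $\varepsilon,\varrho>0$, depending also on $R$, such that the following holds for $\|\phi\|_\infty<\varepsilon$ and all finite $A\subset V$.
\begin{enumerate}[(i)]
\item For every finite $\Lambda$, the denominator in \eqref{eq:pert} is nonzero and $|\mu_{\Lambda,\phi}(\sigma_A)|\le\varrho^{-|A|}$.
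\item The limit $\mu^+_\phi(\sigma_A)=\lim_{\Lambda\uparrow V}\mu_{\Lambda,\phi}(\sigma_A)$ exists and is holomorphic in $\phi$.
\item For real $\phi$ these limits define a Gibbs measure of the perturbed model, and $\mu^+_\phi(\sigma_x)\ge m_0/2$ for all $x\in V$.
\end{enumerate}
\end{theorem}

Flipping all spins gives the same statement for the minus state. The two phases therefore extend to distinct analytic branches on an open set of interactions.

\subsection{Quasi-transitive graphs}
In the presence of symmetry we obtain a dichotomy on the entire coexistence line.

\begin{corollary}\label{cor:qt}
Let $G$ be infinite, connected, locally finite and quasi-transitive.
\begin{enumerate}[(i)]
\item If $G$ is nonamenable, then there is an open neighbourhood of $(\beta_c,\infty)\times\{0\}$ in $\mathbb R^2$ on which $(\beta,h)\mapsto\mu^+_{\beta,h}(\sigma_A)$ is analytic for every finite $A$. In particular, the spontaneous magnetization, the energy and the susceptibility $\partial_h\mu^+_{\beta,h}(\sigma_x)|_{h=0}$ are analytic on $(\beta_c,\infty)$.
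\item If $G$ is amenable, then the conclusion of Theorem~\ref{thm:zero} fails for every $\beta>\beta_c$.
\end{enumerate}
\end{corollary}

Isakov's theorem concerns the pressure, which on a nonamenable graph is naturally defined through finite approximations. We say that finite graphs $G_n=(V_n,E_n)$ of uniformly bounded degree converge locally to a transitive graph $G$ if, for each $R$, the proportion of vertices whose $R$-ball is isomorphic to that of $G$ tends to one.

\begin{corollary}\label{cor:pressure}
Suppose that $G_n$ converges locally to a connected nonamenable transitive graph $G$ and pick $\beta>\beta_c$. Then there is a function $P^+$, analytic near $0$, such that for all real $h$
\[
\lim_{n\to\infty}\frac1{|V_n|}\log\sum_{\sigma\in\{\pm1\}^{V_n}}\exp\Big(\beta\sum_{e\in E_n}\sigma_e+h\sum_{x\in V_n}\sigma_x\Big)=P^+(|h|).
\]
\end{corollary}

\section{Comparison tools}\label{sec:tools}
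In \S\ref{sec:tools}--\S\ref{sec:complex} we assume \HG{} and \Hb. We need to compare systems from which vertices have been deleted. For finite $\Lambda,S\subset V$, let $E^S_\Lambda$ be the set of edges that meet $\Lambda$ and avoid $S$, and write
\[
Z^S_\Lambda[F](h)=2^{-|\Lambda\cup S|}\sum_{\sigma\in\{\pm1\}^{\Lambda\cup S}}F(\sigma)\exp\Big(\beta\sum_{e\in E^S_\Lambda}\sigma_e+\sum_{x\in\Lambda\setminus S}h_x\sigma_x\Big).
\]
Spins outside $\Lambda\cup S$ equal $+1$, while those in $S$ are independent fair signs. We omit $F$ if $F=1$ and $S$ if $S=\emptyset$. The expectation at $h=0$ is denoted by $\av{\cdot}^S_\Lambda$, and $m^S_\Lambda(x)=\av{\sigma_x}^S_\Lambda$.

The Griffiths inequalities \cite{FV} state that $\av{\sigma_A}\ge0$ and $\av{\sigma_A\sigma_B}\ge\av{\sigma_A}\av{\sigma_B}$ for nonnegative interactions. Hence $\av{\sigma_A}^S_\Lambda$ increases with $\beta$ and decreases with $\Lambda$ and $S$. The limit $m^S=\lim_{\Lambda\uparrow V}m^S_\Lambda$ exists, and
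\begin{equation}\label{eq:grif}
m^S_\Lambda\ge m^{S'}\ \text{ for } S\subset S',\qquad
m^S_\Lambda(x)\ge\tanh(\beta)\,m^S_\Lambda(z)\ \text{ for adjacent } x,z\notin S.
\end{equation}
The next result uses weights modelled on the profiles in \cite{HJSS}.

\begin{lemma}\label{lem:drift}
Pick finite sets $\Lambda'\subset\Lambda$ and $S\ne\emptyset$, together with $1\le l\le1+\iota/(2\Delta)$. Let $\xi$ denote the distance of a vertex or an edge to $S$, and put
\[
f(x)=1-\frac{m^S_\Lambda(x)}{m_{\Lambda'}(x)},\qquad \eta(e)=\av{\sigma_e}_{\Lambda'}-\av{\sigma_e}^S_\Lambda .
\]
Then at every inverse temperature that is at least $\beta_0$ we have
\[
\sum_{x\in V}l^{\xi(x)}f(x)\le\frac{2}{\iota m_0^2}\sum_{e\in E}l^{\xi(e)}\eta(e).
\]
\end{lemma}
\begin{proof}
Lebowitz's inequality \cite{Leb} states that if the couplings and fields of $\av{\cdot}$ dominate the absolute values of those of $\av{\cdot}'$, then
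\[
\av{\sigma_x\sigma_y}-\av{\sigma_x\sigma_y}'\ge\big|\av{\sigma_x}\av{\sigma_y}'-\av{\sigma_x}'\av{\sigma_y}\big|.
\]
Since pinning is a limit of large fields, this gives $\eta(xy)\ge m_0^2|f(x)-f(y)|$.

The function $v=l^\xi f$ is nonnegative and finitely supported. Applying \HG{} to its level sets yields $\iota\sum_x v(x)\le\sum_{xy\in E}|v(x)-v(y)|$. For an edge with $\xi(x)\le\xi(y)$ we have
\[
|v(x)-v(y)|\le l^{\xi(x)}|f(x)-f(y)|+(l-1)v(y).
\]
The last terms sum to at most $\frac\iota2\sum_xv(x)$ and can be absorbed.
\end{proof}

We also use the switching lemma \cite{Aiz,ADS}, in a form that allows different boundary conditions. Add a ghost vertex $\mathfrak g$ and edges $x\mathfrak g$ with couplings $J_{x\mathfrak g}=h_x$, and put $J_e=\beta$ for $e\in E$. A current on a finite set of edges is an $\mathbb N_0$-valued function $n$ with weight $\prod_eJ_e^{n(e)}/n(e)!$. Its source set $\partial n$ consists of the vertices at which the total current is odd.

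Given finite edge sets $E_1\subset E_2$ and vertex sets $\Lambda'\subset\Lambda$, let $\cN(A,B)$ be the set of pairs of currents $n_i$ on $E_i$ with
\[
\partial n_1\cap\Lambda=A\cap\Lambda,\qquad\partial n_2\cap\Lambda'=B\cap\Lambda'.
\]
We write $\wt$ for the total product weight of a set of pairs. An edge is \emph{open} if it lies in $E_1$ and $n_1+n_2>0$ on it. The open cluster of $y$ is denoted by $K_y$. We put $\cO=\{\mathfrak g\}\cup(V\setminus\Lambda)$ and write $y\leftrightarrow\cO$ if $K_y$ meets $\cO$. Finally, $\mathcal F_A$ is the event that every cluster that avoids $\cO$ contains an even number of vertices of $A$.

\begin{lemma}\label{lem:switch}
For all complex fields we have $\wt\cN(A,B)=\wt\big(\cN(\emptyset,A\triangle B)\cap\mathcal F_A\big)$.
\end{lemma}
\begin{proof}
Fix $n=n_1+n_2$. On both sides it must satisfy $\partial n\cap\Lambda'=(A\triangle B)\cap\Lambda'$. Its contribution to the left side is its weight times the number of subgraphs of the multigraph $n|_{E_1}$ whose odd vertices in $\Lambda$ are those of $A\cap\Lambda$. Such a subgraph exists precisely on $\mathcal F_A$. In that case, taking the symmetric difference with one of them shows that their number is the same as for $A=\emptyset$.
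\end{proof}

\section{Surface magnetization}\label{sec:surface}
In this section we show that the boundary of any deleted set stays magnetized on average, and we use this to construct hulls. For finite $K\subset V$ we write
\[
\Psi(K)=\sum_{(x,z)\in\partial K}m^K(z)^2 .
\]

\begin{lemma}\label{lem:surface}
There exists $\kappa>0$ such that $\Psi(K)\ge2\kappa|K|$ for all finite $K\subset V$.
\end{lemma}
\begin{proof}
Take $\Lambda\supset K\neq\emptyset$ and let $F(b)=\log Z_\Lambda(0)-\log Z^K_\Lambda(0)$, evaluated at inverse temperature $b$. With $\Lambda'=\Lambda$ and $S=K$ in Lemma~\ref{lem:drift}, we have $F'(b)=\sum_e\eta(e)$ and $0\le F(b)\le b\Delta|K|$. That lemma, with $l=1$, hence provides a $b\in[\beta_0,\beta]$ at which
\[
\sum_xf(x)\le M|K|,\qquad M=\frac{2\beta\Delta}{\iota m_0^2(\beta-\beta_0)} .
\]
If $m^K_\Lambda(x)<m_0/2$ at $\beta$, then the same holds at $b$, and $f(x)>1/2$ there. Letting $\Lambda\uparrow V$, we see that at most $2M|K|$ vertices have $m^K<m_0/2$ at $\beta$.

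Choose an integer $j$ with $(1+\iota/\Delta)^j\ge2M+1$. By \HG, at least $(2M+1)|K|$ vertices lie within distance $j$ of $K$. At least $|K|$ of these vertices $v$ satisfy $m^K(v)\ge m_0/2$, and they lie outside $K$. A shortest path from such a $v$ to $K$ ends with a pair $(x,z)\in\partial K$. By \eqref{eq:grif} we have $m^K(z)\ge(\tanh\beta)^jm_0/2$. Each pair arises from at most $\Delta^j$ vertices $v$, so we can take $2\kappa=\Delta^{-j}(\tanh\beta)^{2j}m_0^2/4$.
\end{proof}

We now fix a finite set $W\subset V$. No constant below depends on it. For $S\subset W$ we define
\[
\Theta(S)=\min_{S\subset D\subset W}\big(\Psi(D)-\kappa|D|\big).
\]
The \emph{hull} $\bar S$ is a minimizer of smallest cardinality, chosen once and for all. Note that $\bar\emptyset=\emptyset$ and that $\bar S$ is its own hull.

\begin{lemma}\label{lem:hull}
For all $S,K\subset W$ the following claims hold.
\begin{enumerate}[(i)]
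\item We have $\kappa|\bar S|\le\Theta(S)\le\Delta|S|$.
\item We have $\Theta(S\cup K)\le\Theta(S)+\Delta|K\setminus\bar S|$.
\item Every $U\subset W\setminus\bar S$ satisfies $\sum_{(x,z)\in\partial U,\,z\notin\bar S}m^{\bar S\cup U}(z)^2\ge\kappa|U|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (i) follows from Lemma~\ref{lem:surface} and the choice $D=S$. For $U\subset W\setminus\bar S$, monotonicity in the deleted set gives
\[
\Psi(\bar S\cup U)-\Psi(\bar S)\le\sum_{(x,z)\in\partial U,\,z\notin\bar S}m^{\bar S\cup U}(z)^2\le\Delta|U|.
\]
By minimality, the left side is at least $\kappa|U|$, which proves (iii). Taking $U=K\setminus\bar S$ and $D=\bar S\cup U$ proves (ii).
\end{proof}

\section{Zero field regime}\label{sec:real}
Here we estimate the clusters that account for the difference between deleting a set $T$ and pinning a larger set $D$. We pick $\Lambda,T,D\subset W$ with
\begin{equation}\label{eq:setting}
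\bar T\subset D=\bar D\ne\emptyset,\qquad\text{and put}\qquad\Lambda'=\Lambda\setminus D .
\end{equation}
We take $h=0$, $E_1=E^T_\Lambda$ and $E_2=E_\Lambda$. Expanding the exponentials shows that $\wt\cN(A,B)$ is a fixed multiple of $\av{\sigma_A}^T_\Lambda\av{\sigma_B}_{\Lambda'}$ whenever $A\cap T=\emptyset$. Let $\PP^B$ be the normalized weight on $\cN(\emptyset,B)$, and write
\[
q_y(K)=m_{\Lambda'}(y)\,\PP^{\{y\}}(K_y=K),\qquad y\in K\subset\Lambda\setminus T .
\]
Lemma~\ref{lem:switch} gives
\begin{equation}\label{eq: mass}
\sum_Kq_y(K)=m_{\Lambda'}(y)-m^T_\Lambda(y).
\end{equation}
We measure clusters only outside the hull of $T$. Namely, $U(K)$ is the set of vertices in $\Lambda\setminus\bar T$ at distance at most one from $K$, and $\|K\|=|U(K)|$.

\begin{proposition}\label{prop:real}
There exist $\alpha,C_*>0$ such that, in the setting \eqref{eq:setting},
\[
\sum_{y\in\Lambda\setminus T}\ \sum_{y\in K\subset\Lambda\setminus T}q_y(K)\,e^{\alpha\|K\|}\le C_*|D| .
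\]
\end{proposition}

For $K\subset\Lambda\setminus T$, a \emph{contact} of $K$ is an edge $xz\in E^T_\Lambda$ that meets $\Lambda\setminus\bar T$, has $x\in K$, and has $z$ joined to $\cO$ by an open path that avoids $K$. This path may have length zero. Let $\tau(K)$ be the number of contacts. We first show that contacts are plentiful, and then that a cluster with many contacts is unlikely to avoid $\cO$.

\begin{lemma}\label{lem:contacts}
Put $\gamma=\kappa\tanh^2\beta/(2\Delta)$ and pick $K\subset\Lambda\setminus T$. Condition $\PP^B$ on the currents on all edges that meet $K$, and suppose that $n_1$ vanishes on the edges that leave $K$. Then $\tau(K)\ge\gamma\|K\|$ with conditional probability at least $\gamma/\Delta$.
\end{lemma}
\begin{proof}
The remaining currents live on $E^{T\cup K}_\Lambda$ and $E^K_\Lambda$. The first has no sources in $\Lambda$, while the second has some source set $B'$ in $\Lambda'$. Write $\mu=m^{T\cup K}_\Lambda$. By Lemma~\ref{lem:switch} and the Griffiths inequalities, a vertex $z\notin T\cup K$ is joined to $\cO$ off $K$ with probability
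\[
\mu(z)\,\frac{\av{\sigma_{B'}\sigma_z}^K_{\Lambda'}}{\av{\sigma_{B'}}^K_{\Lambda'}}\ge\mu(z)\,m^K_{\Lambda'}(z)\ge\mu(z)^2 .
\]

Let $U=U(K)$ and consider $(x,z)\in\partial U$ with $z\notin\bar T$. Since $T\cup K\subset\bar T\cup U$, we have $\mu(z)\ge m^{\bar T\cup U}(z)$. If $x\in K$, then $xz$ is a contact with probability at least $\mu(z)^2$. Otherwise $x$ has a neighbour $x'\in K$, and $x'x$ is a contact with probability at least $\mu(x)^2\ge\tanh^2(\beta)\mu(z)^2$.

Each edge is obtained in this way at most $\Delta$ times. By Lemma~\ref{lem:hull}(iii), the conditional mean of $\tau(K)$ is therefore at least $2\gamma\|K\|$. Every contact meets $U$, so $\tau(K)\le\Delta\|K\|$ and the claim follows.
\end{proof}

\begin{lemma}\label{lem:repulsion}
Consider a finite graph in which some edges have prescribed states, while the remaining \emph{random} edges are open independently with probability $p$. Let $\mathcal C$ be the union of the clusters that meet a given vertex set, and pick a vertex $u$, an integer $N\ge1$ and $s\ge0$. The probability that $u\notin\mathcal C$, at most $N$ random edges meet $K_u$, and at least $s$ random edges join $K_u$ to $\mathcal C$ is at most $2e^{-p^2s^2/(2N)}$.
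\end{lemma}
\begin{proof}
Explore $K_u$ by revealing the random edges that meet it, one at a time. Let $Y$ be the running sum of $\mathbf 1_{\text{open}}-p$. Define $Y'$ in the same way, but first reveal all edges that meet $\mathcal C$ and leave these out of the sum. Both processes are stopped centred Bernoulli walks.

On the event in question, both stop within $N$ steps and their final values satisfy $Y'-Y\ge ps$. Hence $Y'$ reaches $ps/2$ or $Y$ reaches $-ps/2$. By Hoeffding's maximal inequality, each alternative has probability at most $e^{-p^2s^2/(2N)}$.
\end{proof}

Let $\mathcal G$ be generated by the parities of $n_1$ and $n_2$ on all edges, together with their values on the edges that avoid $\Lambda\setminus\bar T$. The source constraints involve only parities. Given $\mathcal G$, we are therefore in the situation of Lemma~\ref{lem:repulsion}, with $p=1-\cosh^{-2}\beta$. The random edges are those in $E^T_\Lambda$ that meet $\Lambda\setminus\bar T$ and carry two even currents. At most $\Delta\|K\|$ of them meet a given set $K$, and every closed contact is one of them.

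\begin{lemma}\label{lem:tail}
There exist $c,C>0$ such that $\sum_{\|K\|=k}q_y(K)\le Ce^{-ck}$ for all $y\in\Lambda\setminus T$ and $k\ge0$.
\end{lemma}
\begin{proof}
The case $k=0$ is trivial. For $k\ge1$, let $\mathcal A$ be the event that $y\not\leftrightarrow\cO$ and $\|K_y\|=k$. Conditioning on $K_y$ and applying Lemmas~\ref{lem:contacts} and~\ref{lem:repulsion} in turn, we find
\[
\PP^{\{y\}}(\mathcal A)\le\frac\Delta\gamma\,\PP^{\{y\}}\big(\mathcal A,\ \tau(K_y)\ge\gamma k\big)\le\frac{2\Delta}\gamma\,e^{-p^2\gamma^2k/(2\Delta)} .\qedhere
\]
\end{proof}

This bound alone cannot be summed over $y$, since $G$ grows exponentially. At this point we need the weights in Lemma~\ref{lem:drift}.

\begin{lemma}\label{lem:weighted}
Let $\xi$ be the distance to $D$. There exist $l>1$ and $C>0$ such that
\[
\sum_{y\in\Lambda}l^{\xi(y)}\big(m_{\Lambda'}(y)-m^D_\Lambda(y)\big)\le C|D| .
\]
\end{lemma}
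\begin{proof}
We use the currents above with $T=D$. By Lemma~\ref{lem:drift} with $S=D$, it suffices to bound $\sum_el^{\xi(e)}\eta(e)$ by a multiple of $|D|$. The edges that meet $D$ contribute at most $\Delta|D|$, and those that avoid $\Lambda\cup D$ contribute nothing. It remains to consider $e\in E^D_\Lambda$.

\textbf{Step 1:} Lemma~\ref{lem:switch} gives
\[
\eta(e)=\wt\big(\cN(\emptyset,e)\setminus\mathcal F_e\big)\big/\wt\cN(\emptyset,\emptyset).
\]
Off $\mathcal F_e$ the edge $e$ is closed. Setting $n_2(e)=1$ removes the sources and multiplies the weight by $\beta$. Hence $\beta\eta(e)$ is the $\PP^\emptyset$-probability that $(n_1,n_2)(e)=(0,1)$ and that, after closing $e$, some cluster $K\subset\Lambda'$ contains exactly one endpoint $x$ of $e$.

Call an edge odd if $n_1+n_2$ is odd on it. Let $Q\subset K$ be the set of vertices joined to $x$ by odd edges of $E^D_\Lambda\setminus\{e\}$. There are no sources in $Q$, so an even number of odd edges leave it. One of these is $e$, and all others end in $D$. Thus some $u\in Q$ is adjacent to $D$, and $\xi(e)\le|K|\le\|K\|$. Let $\mathcal B(e,u,k)$ be the event above, restricted by the conditions $u\in Q$ and $\|K\|=k$. We have shown that
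\begin{equation}\label{eq:bridge}
\beta\sum_{e\in E^D_\Lambda}l^{\xi(e)}\eta(e)\le\sum_{u\in\Lambda',\ \xi(u)=1}\ \sum_{k\ge1}l^k\sum_e\PP^\emptyset\big(\mathcal B(e,u,k)\big).
\end{equation}

\textbf{Step 2:} Fix $u$ and $k$, and consider the graph formed by the odd edges of $E^D_\Lambda$. Call one of its edges $e$ admissible if, after removing $e$, the component $Q_e$ of $u$ has at most $k$ vertices and contains exactly one endpoint of $e$. Admissibility is $\mathcal G$-measurable and is necessary for $\mathcal B(e,u,k)$.

Choose an admissible $e$ whose endpoint in $Q_e$ is farthest from $u$ in this graph. Every admissible edge meets $Q_e$, since otherwise it could only be reached through $e$ and would be farther away. There are hence at most $\Delta k$ admissible edges.

\textbf{Step 3:} Given $\mathcal B(e,u,k)$, Lemma~\ref{lem:contacts} shows that $\tau(K)\ge\gamma k$ with probability at least $\gamma/\Delta$. All contacts other than $e$ are closed. We condition on $\mathcal G$ and apply Lemma~\ref{lem:repulsion} for each admissible $e$, with that edge declared closed. This yields
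\[
\sum_e\PP^\emptyset\big(\mathcal B(e,u,k)\big)\le\frac\Delta\gamma\cdot\Delta k\cdot2\exp\Big(-\frac{p^2(\gamma k-1)_+^2}{2\Delta k}\Big).
\]
The right side decays exponentially in $k$, and at most $\Delta|D|$ vertices $u$ occur in \eqref{eq:bridge}. The claim follows for $l$ sufficiently close to $1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:real}]
Take $c$ from Lemma~\ref{lem:tail} and put $\delta=c/(2\log\Delta)$. At most $\Delta e^{ck/2}|D|$ vertices $y$ have $\xi(y)\le\delta k$, and for these we use Lemma~\ref{lem:tail}. For the others we use \eqref{eq: mass}, the inequality $m^T_\Lambda\ge m^D_\Lambda$ and Lemma~\ref{lem:weighted}. We obtain
\[
\sum_y\sum_{\|K\|=k}q_y(K)\le C|D|\big(e^{-ck/2}+l^{-\delta k}\big),
\]
so any positive $\alpha<\min\{c/2,\ \delta\log l\}$ will do.
\end{proof}

\section{Complex field regime}\label{sec:complex}
We now turn to Theorem~\ref{thm:zero}. For $\Lambda,S\subset W$ and $h\in\C^W$ we introduce the ratios
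\[
\rho^S_\Lambda[F]=\frac{Z^S_\Lambda[F](h)}{Z^S_\Lambda(0)}\cdot\frac{Z_\Lambda(0)}{Z_\Lambda(h)},\qquad\rho^S_\Lambda=\rho^S_\Lambda[1].
\]
They are defined as long as $Z_\Lambda(h)\neq0$ for all $\Lambda\subset W$, which we assume in the next two lemmas. Their numerators are allowed to vanish. The first lemma relates these ratios through the zero field weights $q_y$.

\begin{lemma}\label{lem:identity}
In the setting \eqref{eq:setting}, every $y\in\Lambda\setminus T$ satisfies
\begin{equation}\label{eq:X}
X^T_y:=\rho^T_\Lambda\,\rho^\emptyset_{\Lambda'}[\sigma_y]-\rho^T_\Lambda[\sigma_y]
=\sum_{y\in K\subset\Lambda\setminus T}q_y(K)\,e^{-h(K\cap D)}\,\rho^{T\cup K}_\Lambda\,\rho^K_{\Lambda'},
\end{equation}
where $h(A)=\sum_{x\in A}h_x$.
\end{lemma}
\begin{proof}
Add the ghost edges at $\Lambda\setminus T$ to $E_1=E^T_\Lambda$, and those at $\Lambda$ to $E_2=E_\Lambda$. For $A\cap T=\emptyset$ we then have
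\[
\wt\cN(A,B)=e^{\beta|E_\Lambda\setminus E_{\Lambda'}|+h(\Lambda\cap D)}\,Z^T_\Lambda[\sigma_A]\,Z_{\Lambda'}[\sigma_B].
\]
By Lemma~\ref{lem:switch}, the difference $\wt\cN(\emptyset,\{y\})-\wt\cN(\{y\},\emptyset)$ is the weight of the pairs in $\cN(\emptyset,\{y\})$ with $y\not\leftrightarrow\cO$. We split it according to $K=K_y$.

The only edges leaving $K$ that can carry current end in $T\subset D$, where $n_2$ is unconstrained. The sum therefore factorizes. The edges that meet $K$ give a factor that does not depend on $h$, because their ghost edges carry no current. The remaining edges give
\[
e^{\beta|E^K_\Lambda\setminus E^K_{\Lambda'}|+h((\Lambda\cap D)\setminus K)}\,Z^{T\cup K}_\Lambda Z^K_{\Lambda'} .
\]
Consequently, there are numbers $a_y(K)\ge0$, independent of $h$, such that
\[
Z^T_\Lambda\,Z_{\Lambda'}[\sigma_y]-Z^T_\Lambda[\sigma_y]\,Z_{\Lambda'}=\sum_Ka_y(K)\,e^{-h(K\cap D)}\,Z^{T\cup K}_\Lambda Z^K_{\Lambda'} .
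\]
At $h=0$, the term indexed by $K$ equals $q_y(K)Z^T_\Lambda(0)Z_{\Lambda'}(0)$. Eliminating $a_y(K)$ gives \eqref{eq:X}.
\end{proof}

We fix $u\in\C^W$ with $\max_x|u_x|\le1$ and follow the ray $h=tu$. With the constants of Proposition~\ref{prop:real}, we define
\[
L=\frac{2C_*+3}{\kappa},\qquad r=\frac{\alpha}{L\Delta(\Delta+2)},\qquad\Gamma(S)=L\Theta(S)-|S| .
\]
Our supersolution is $e^{t\Gamma(S)}$. The term $-|S|$ is there to absorb the exponential factor in \eqref{eq:X}.

\begin{lemma}\label{lem:super}
Suppose that at some $t\in[0,r]$ we have
\begin{equation}\label{eq:barrier}
|\rho^S_\Lambda|\le e^{t\Gamma(S)}\qquad\text{for all }\Lambda,S\subset W.
\end{equation}
Then $|\frac{d}{dt}\rho^S_\Lambda|\le(\Gamma(S)-1)e^{t\Gamma(S)}$ at this $t$, for all $\Lambda,S\subset W$ with $S\ne\emptyset$.
\end{lemma}
\begin{proof}
Put $D=\bar S$. Both $T=S$ and $T=\emptyset$ satisfy \eqref{eq:setting}. Differentiation gives
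\[
\frac d{dt}\rho^S_\Lambda=\sum_{y\in\Lambda\setminus S}u_y\rho^S_\Lambda[\sigma_y]-\rho^S_\Lambda\sum_{y\in\Lambda}u_y\rho^\emptyset_\Lambda[\sigma_y].
\]
We insert the definitions of $X^S_y$ and $X^\emptyset_y$. The terms containing $\rho^\emptyset_{\Lambda'}[\sigma_y]$ cancel for $y\notin S$, while $\rho^\emptyset_{\Lambda'}[\sigma_y]=1$ for $y\in S$. Hence
\begin{equation}\label{eq:ode}
\frac d{dt}\rho^S_\Lambda=-\sum_{y\in\Lambda\setminus S}u_yX^S_y+\rho^S_\Lambda\sum_{y\in\Lambda}u_yX^\emptyset_y-\rho^S_\Lambda\sum_{y\in\Lambda\cap S}u_y .
\end{equation}

Consider a term of \eqref{eq:X} with $T\in\{\emptyset,S\}$. We have $K\cap T=\emptyset$ and $K\setminus\bar T\subset U(K)$. Lemma~\ref{lem:hull}(ii) thus shows that
\[
|K\cap D|+\Gamma(T\cup K)\le\Gamma(T)+L\Delta\|K\| .
\]
Moreover, $\rho^K_{\Lambda'}=\rho^{K'}_{\Lambda'}$, where $K'$ consists of the vertices of $K$ at distance at most one from $\Lambda'$. Each of these is within distance one of $U(K)$, because $\Lambda'\subset\Lambda\setminus\bar T$. By Lemma~\ref{lem:hull}(i),
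\[
\Gamma(K')\le L\Delta|K'|\le L\Delta(\Delta+1)\|K\| .
\]
Combining these bounds with \eqref{eq:barrier}, the choice of $r$ and Proposition~\ref{prop:real}, we arrive at
\[
\sum_y|X^T_y|\le e^{t\Gamma(T)}\sum_y\sum_Kq_y(K)e^{\alpha\|K\|}\le C_*|\bar S|\,e^{t\Gamma(T)} .
\]
Since $\Gamma(\emptyset)=0$, the right side of \eqref{eq:ode} has modulus at most $(2C_*+1)|\bar S|e^{t\Gamma(S)}$. On the other hand, Lemma~\ref{lem:hull}(i) gives $\Gamma(S)\ge(L\kappa-1)|\bar S|=(2C_*+2)|\bar S|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Let $I$ be the set of $t\in[0,r]$ at which $Z_\Lambda(tu)\ne0$ for all $\Lambda\subset W$ and \eqref{eq:barrier} holds. Clearly $0\in I$. Since $Z^\Lambda_\Lambda=1$, the case $S=\Lambda$ of \eqref{eq:barrier} reads
\[
|Z_\Lambda(tu)|\ge Z_\Lambda(0)\,e^{-t\Gamma(\Lambda)} .
\]
No zero can thus appear at a limit point of $I$, so $I$ is closed.

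Now pick $t\in I$ with $t<r$. For $S\ne\emptyset$ and small $s>0$, Lemma~\ref{lem:super} bounds $|\rho^S_\Lambda|$ at time $t+s$ by
\[
e^{t\Gamma(S)}\big(1+s(\Gamma(S)-1)\big)+o(s)\le e^{(t+s)\Gamma(S)} .
\]
The case $S=\emptyset$ is trivial and there are finitely many pairs $(\Lambda,S)$. Hence $I$ contains a right neighbourhood of $t$. It follows that $I=[0,r]$, and in particular $Z_W(ru)\ne0$. Both $W$ and $u$ were arbitrary.
\end{proof}

\section{Analytic continuation}\label{sec:general}
In this section we derive the remaining results. The expansion of $G$ enters only through Theorem~\ref{thm:zero}.

\begin{lemma}\label{lem:asano}
Suppose that the conclusion of Theorem~\ref{thm:zero} holds. Let $X_1,\dots,X_n\subset V$ be finite nonempty sets such that each vertex lies in at most $N$ of them, and put $\varrho=\tanh(r/N)$. Then for every finite $\Lambda$ we have
\[
\Big\langle\prod_{i=1}^n(1+z_i\sigma_{X_i})\Big\rangle_\Lambda\ne0\qquad\text{whenever }|z_i|<\varrho^{|X_i|}\text{ for all }i.
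\]
\end{lemma}
\begin{proof}
For $|v|<\varrho$ we can write $1+v\sigma_x=e^{a\sigma_x}/\cosh a$, where $a=\artanh v$ satisfies $|a|<r/N$. Hence $\av{\prod_i\prod_{x\in X_i}(1+v_i\sigma_x)}_\Lambda$ is nonzero if all $|v_i|<\varrho$.

View this expression as a polynomial $a_0+\dots+a_kv_1^k$ with $k=|X_1|$. Its roots have modulus at least $\varrho$, so $a_0\ne0$ and $|a_k|\le\varrho^{-k}|a_0|$. Therefore $a_0+z_1a_k\ne0$ for $|z_1|<\varrho^k$. This replaces the first product by $1+z_1\sigma_{X_1}$, and we repeat the step for $i=2,\dots,n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
Choose $N$ so that the sets in $\mathcal X_R$ have at most $N$ elements and each vertex lies in fewer than $N$ of them. Put $\varrho=\tanh(r/N)$ and $\varepsilon=\arctan(\varrho^N)$. We have
\[
e^{\phi_X\sigma_X}=\cosh(\phi_X)\big(1+\tanh(\phi_X)\sigma_X\big),\qquad|\tanh\phi_X|\le\tan|\phi_X|<\varrho^N .
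\]
For $A\ne\emptyset$, Lemma~\ref{lem:asano} shows that $\av{(1+z\sigma_A)e^{H_\phi}}_\Lambda\ne0$ whenever $|z|<\varrho^{|A|}$. This proves (i).

Turning to (ii), we write $\phi=\phi^1-\phi^2+i\phi^3-i\phi^4$ with bounded $\phi^j\ge0$. We put $\phi(\zeta)=\sum_j\zeta_j\phi^j$ for $\zeta\in\C^4$. The functions $\zeta\mapsto\mu_{\Lambda,\phi(\zeta)}(\sigma_A)$ are holomorphic and uniformly bounded on the convex open set where $\|\phi(\zeta)\|_\infty<\varepsilon$. For small positive $\zeta_j$ they decrease with $\Lambda$, by the Griffiths inequalities. Vitali's theorem gives convergence on the whole set, and in particular at $\zeta=(1,-1,i,-i)$. A pointwise limit of uniformly bounded holomorphic functions of $\phi$ is holomorphic.

For real $\phi$ the limit is a Gibbs measure, because the interaction has finite range. The Schwarz lemma gives $|\mu^+_\phi(\sigma_x)-\mu^+_0(\sigma_x)|\le2\|\phi\|_\infty/(\varrho\varepsilon)$. We obtain (iii) upon decreasing $\varepsilon$.
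\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qt}]
Pick $\beta_c<\beta_0<\beta$. The magnetization at $\beta_0$ is positive at every vertex by \eqref{eq:grif} and takes finitely many values, so \Hb{} holds. Now let $\phi$ equal $h$ on singletons, $\beta'-\beta$ on edges and zero otherwise. For real parameters we have $\mu^+_\phi=\mu^+_{\beta',h}$, so (i) follows from Theorem~\ref{thm:analytic}.

If $G$ is amenable, then the Gibbs measure is unique for $h\ne0$ \cite{JS}. For $h<0$ the plus state thus equals the minus state and has negative magnetization. If the conclusion of Theorem~\ref{thm:zero} held, the preceding proof would make $\mu^+_{\beta,h}(\sigma_x)$ continuous at $h=0$, where it is positive. This contradiction proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pressure}]
Pick a constant field $h>0$ and let $\Lambda$ be the $R$-ball around $y\in V$. We first compare free and plus boundary conditions on $\Lambda$. Apply Lemma~\ref{lem:switch} with $\Lambda'=\Lambda$, taking the edges inside $\Lambda$ for $E_1$ and $E_\Lambda$ for $E_2$, both with the ghost edges at $\Lambda$. The two magnetizations at $y$ then differ by at most the probability that $y\not\leftrightarrow\mathfrak g$ in $\cN(\emptyset,\{y\})$.

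On this event, parity forces $K_y$ to reach the boundary of the ball. It thus has at least $R$ vertices, all with closed ghost edges. Conditioning on all parities and on the currents on $E$, we bound the probability by $(\cosh h)^{-2R}$.

By the Griffiths inequalities, the average magnetization $M_n(h)$ of $G_n$ therefore converges to $\mu^+_{\beta,h}(\sigma_y)$, and $M_n(h)\ge\tanh h$. The pressure of $G_n$ is even in $h$. For $h\ge0$ it equals
\[
h+\beta\frac{|E_n|}{|V_n|}+\int_h^\infty\big(1-M_n(s)\big)\,ds .
\]
By dominated convergence this tends to $P^+(h):=h+\frac\beta2\deg(y)+\int_h^\infty\big(1-\mu^+_{\beta,s}(\sigma_y)\big)ds$. Corollary~\ref{cor:qt} shows that $P^+$ is analytic near $0$.
\end{proof}

\section{Examples}\label{sec:ex}
We close with a solvable case, which shows the limits of our results, and a case without a tree structure.

\begin{example}[Trees]
On the $(k+1)$-regular tree with $k\ge2$, the plus state is described by the largest fixed point of
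\[
v\mapsto h+k\artanh(\tanh\beta\,\tanh v).
\]
This map is bistable when $k\tanh\beta>1$ and
\[
|h|<h_*(\beta):=\max_{v\ge0}\big(k\artanh(\tanh\beta\,\tanh v)-v\big).
\]
The positive fixed point is lost in a fold at $h=-h_*(\beta)$, where the magnetization jumps. Hence $\varepsilon\le h_*(\beta)$ in Theorem~\ref{thm:analytic}. Since $h_*(\beta)\to0$ as $\beta\downarrow\beta_c$, the neighbourhood in Corollary~\ref{cor:qt} has to shrink near the critical point. We do not claim that our constants capture the correct rate.
\end{example}

\begin{example}[Hyperbolic tessellations]
The graph of a regular $\{p,q\}$-tessellation with $(p-2)(q-2)>4$ is transitive and nonamenable. By Corollary~\ref{cor:qt}, no local observable of its plus state has a singularity at any $\beta>\beta_c$ and $h=0$. The symmetry group is residually finite, so the graph is a local limit of tessellations of compact surfaces. By Corollary~\ref{cor:pressure}, the two branches of their limiting pressure continue analytically through $h=0$. For the square tori that approximate $\Z^2$, this fails at low temperature \cite{Isakov}.
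\end{example}

\end{document}
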